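\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\bq}{\mathbb Q}
\newcommand{\br}{\mathbb R}
\newcommand{\bc}{\mathbb C}
\newcommand{\bp}{\mathbb P}
\newcommand{\co}{\mathcal O}
\newcommand{\cl}{\mathcal L}
\newcommand{\cm}{\mathcal M}
\newcommand{\cv}{\mathcal V}
\newcommand{\fg}{\mathfrak g}
\newcommand{\hh}{\hat h}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}

\title{Integral points and nilpotent quotients of the fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that if a smooth quasi-projective variety has a Zariski dense set of integral points, then its unipotent fundamental group is nilpotent of class at most two. This bound is sharp. The main step is an asymptotic formula for the heights of rational points on a generically finite cover of an abelian variety.
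\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth quasi-projective variety over a number field $K\subset\bc$. We say that $X$ \emph{has dense integral points} if, after a finite extension of $K$, some model of $X$ of finite type over a ring of $S$-integers $\co_S$ has a Zariski dense set of $\co_S$-points. The conjectures of Campana \cite{Ca04}, as modified for open varieties by Cadorel, Deng and Yamanoi \cite{CDY}, predict that $\Gamma=\pi_1(X(\bc))$ is then virtually nilpotent. In particular, integral points should not be dense if the unipotent (Malcev) completion of $\Gamma$ has infinite dimension.

In this article we prove the latter prediction, with the best possible bound on the nilpotency class. Write $\Gamma_1=\Gamma$ and $\Gamma_{i+1}=[\Gamma,\Gamma_i]$. If $X$ has dense integral points, we show that
\begin{equation}\Gamma_3/\Gamma_4\ \text{ is finite.}\label{main}\end{equation}
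Equivalently, every torsion free nilpotent quotient of $\Gamma$ has class at most two. It follows that every virtually solvable quotient of $\Gamma$ which is linear over $\bc$ is virtually nilpotent of class at most two. Class two occurs for the complement of the zero section in an ample line bundle on an abelian variety. We prove nothing about quotients which are not virtually solvable, and the conjecture for $\Gamma$ itself remains open.

For projective $X$ the statement is known. The Albanese map is then surjective by Faltings \cite{Fa94}, and this forces $\Gamma_2/\Gamma_3$ to be finite \cite{Ca95}. For open $X$ the map to the semiabelian Albanese variety is dominant by Vojta \cite{Vo96}, which suffices if this map is proper \cite{AC}. Dominance alone does not suffice: in Remark \ref{example} we give a surface with birational Albanese map and infinite $\Gamma_3/\Gamma_4$. The Chabauty--Kim method also relates non-density to the unipotent fundamental group in higher dimension, subject to an inequality for dimensions of Selmer varieties \cite{Ha}. More is known when density of integral points is replaced by a geometric or analytic hypothesis. We refer to \cite{JR} for function fields, to \cite{CDY} for special varieties and entire curves, and to \cite{Ro}, \cite{CDHP} for the bound two in the geometric setting.

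Our Diophantine input is the following. Let $a:Y\to A$ be a generically finite surjection from a projective variety to an abelian variety, let $\hh$ be the N\'eron--Tate height of a symmetric ample line bundle on $A$, and let $D$ be a Cartier divisor on $Y$. Then for every $\epsilon>0$
\begin{equation}\Bigl|h_D(y)-\frac{1}{\deg a}\,h_{a_*D}(a(y))\Bigr|\leq\epsilon\,\hh(a(y))+O(1)\label{heightformula}\end{equation}
for all $y\in Y(K)$ outside a proper closed subset. If $a$ is a blowup and $D$ is exceptional, this is the bound for greatest common divisors which Silverman \cite{Si} deduced from Vojta's conjecture. Its analogues for tori and for entire curves are proved in \cite{BCZ}, \cite{Le} and \cite{Ya}. For (\ref{main}) we need ramified covers as well. The proof of (\ref{heightformula}) follows the method of Vojta \cite{Vo91} and Faltings \cite{Fa91}, \cite{Fa94}. The additional observation is that on a general fibre of the difference map $Y^m\to A^{m-1}$, the average of the $m$ pullbacks of $D$ has almost the same intersection numbers as $a_*D/\deg a$ when $m$ is large.

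The paper is arranged as follows. Section \ref{sec:vol} contains an estimate for volumes which turns such numerical information on a fibre into the existence of sections. In section \ref{sec:heights} we prove (\ref{heightformula}). In section \ref{sec:vertical} we use it to exclude relations among the boundary divisors of $X$ which do not dominate the Albanese variety. In section \ref{sec:pi1} we deduce (\ref{main}) from Morgan's description of the unipotent fundamental group.

Varieties are geometrically integral. Heights and arithmetic intersection numbers are normalized to be independent of the ground field, and a sum $\sum_v$ over places includes the weights $[K_v:\bq_v]/[K:\bq]$. A sequence of algebraic points of a variety is \emph{generic} if every proper closed subset contains only finitely many of its terms. Every dense set of algebraic points contains a generic sequence.

\section{Volumes on a fibration}\label{sec:vol}

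In this section the ground field is algebraically closed of characteristic zero. On a projective variety of dimension $n$, the volume of a nef class is its top self-intersection, and $\vol^{1/n}$ is superadditive on big classes \cite{La}[Thm. 11.4.9]. On a reduced scheme of pure dimension we define the volume as the sum over the components. In dimension zero it is the number of points.

\begin{prop}\label{volprop}
For every integer $e\geq0$ and rational $0<\epsilon<1$ there is $\delta>0$ such that, for all $n>e$ and $C>0$, some integer $M>0$ has the following property. Let $\alpha,\beta,\Delta$ be globally generated line bundles on a projective variety $Z$ of dimension $n$, and put $w=\beta^e\Delta^{n-e}$. Assume that
\begin{itemize}
\item[a)] $w>0$, and the morphism defined by $\Delta$ has image of dimension $n-e$;
\item[b)] if $e\geq1$, then $\alpha^e\Delta^{n-e}\geq(1-\delta)w$ and $\alpha^{e-1}\beta\Delta^{n-e}\leq(1+\delta)w$;
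\item[c)] $\alpha^i\beta^j\Delta^{n-i-j}\leq Cw$ for all $i,j$.
\end{itemize}
Then $\vol(\alpha-(1-\epsilon)\beta+M\Delta)\geq w$.
\end{prop}

It is essential for us that $\delta$ does not depend on $n$. The argument is a relative version of the proof of Diskant's inequality in \cite{BFJ}.

\begin{proof}
We call members of linear systems generic if their coefficients are algebraically independent over the original ground field, which we enlarge for this purpose. Let $D$ be globally generated, $Z'$ a generic member of $|D|$, and $\gamma$ a $\bq$-line bundle. Then
\[h^0(Z,k\gamma+jD)-h^0(Z,k\gamma+(j-1)D)\leq h^0(Z',k\gamma+jD),\]
and the right hand side is nondecreasing in $j$. Summing over $j$ and letting $k\to\infty$ gives
\begin{equation}\vol_Z(\gamma+uD)\leq\vol_Z(\gamma)+n\int_0^u\vol_{Z'}(\gamma+u'D)\,du'\qquad(u\geq0).\label{restrict}\end{equation}
Let $Z_j$ be the intersection of one generic member of $|\beta|$ and $j$ generic members of $|\Delta|$. It is reduced of pure dimension $n-1-j$, and is empty for $j>n-e$. Applying (\ref{restrict}) successively to the components of $Z_0,Z_1,\dots$ we find
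\begin{equation}\vol_{Z_0}(\alpha-u\beta+M\Delta)\leq\sum_{j}\binom{n-1}{j}M^j\vol_{Z_j}(\alpha-u\beta).\label{expand}\end{equation}
For $u\geq0$ each volume on the right is at most $\alpha^{n-1-j}\beta\Delta^j\leq Cw$.

If $e\geq1$ and $0\leq u\leq1$, we claim that the last one satisfies
\begin{equation}\vol_{Z_{n-e}}(\alpha-u\beta)\leq(1+\delta-u)^{e-1}w.\label{top}\end{equation}
For $e=1$ both sides equal $w$. Let $e\geq2$. The incidence variety of the linear systems is irreducible, being a product of projective bundles over $Z$. Hence the components of $Z_{n-e}$ are Galois conjugate and have the same intersection numbers. On each of them $\beta$ is big and $\vol(\alpha)\leq(1+\delta)\vol(\beta)$. If $\alpha-u\beta$ is big there, then
\[\vol(\alpha-u\beta)^{1/(e-1)}+u\vol(\beta)^{1/(e-1)}\leq\vol(\alpha)^{1/(e-1)}.\]
Since $\vol_{Z_{n-e}}(\beta)=w$, this proves (\ref{top}).

Now (\ref{restrict}) with $D=\beta$ gives
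\[\vol(\alpha-(1-\epsilon)\beta+M\Delta)\geq(\alpha+M\Delta)^n-n\int_0^{1-\epsilon}\vol_{Z_0}(\alpha-u\beta+M\Delta)\,du.\]
If $e=0$, the right hand side is at least $w(M^n-O(M^{n-1}))$ by (\ref{expand}). If $e\geq1$, we use (\ref{expand}), (\ref{top}) and $n\binom{n-1}{n-e}=e\binom ne$ to bound it below by
\[w\binom ne M^{n-e}\bigl(1-\delta-(1+\delta)^e+(\epsilon+\delta)^e\bigr)-w\cdot O(M^{n-e-1}).\]
For $\delta\leq1$ the implied constants depend only on $n$ and $C$. The expression in brackets tends to $\epsilon^e$ as $\delta\to0$. Choose $\delta$ so that it is positive, and then choose $M$ large.
\end{proof}

\section{Heights on covers of an abelian variety}\label{sec:heights}

Let $A$ be a nonzero abelian variety over $K$, $Y$ a projective variety over $K$, and $a:Y\to A$ a generically finite surjection. Fix a generic sequence $y_\nu\in Y(K)$ and put $P_\nu=a(y_\nu)$. By Northcott's theorem the height of $P_\nu$ tends to infinity. Since the sequence is arbitrary, the following is equivalent to (\ref{heightformula}).

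\begin{prop}\label{heightprop}
For every Cartier divisor $D$ on $Y$ one has
\[h_D(y_\nu)=\frac1{\deg a}\,h_{a_*D}(P_\nu)+o(\hh(P_\nu)).\]
\end{prop}

\begin{proof}
The divisors $N=\pm(\deg(a)D-a^*a_*D)$ satisfy $a_*N=0$. So it suffices to show that $h_N(y_\nu)\geq-o(\hh(P_\nu))$ whenever $a_*N=0$. We may replace $Y$ by a birational model above it, so we first assume $Y$ normal. If $Y\to Y_0\to A$ is the Stein factorization, then $Y\to Y_0$ is an isomorphism outside a subset of $Y_0$ of codimension at least two. By \cite{RG}[I, 5.7.12], $Y$ is dominated by a blowup of $Y_0$ with centre supported in this subset, and we replace $Y$ by that blowup. Its exceptional divisor $E$ is effective, $-E$ is $a$-ample, and $a_*E=0$.

Let $H_0$ be the line bundle defining $\hh$. For suitable integers $b,c>0$ the class $L=N-bE+c\,a^*H_0$ is ample, and $a_*L=\deg(a)cH_0$. Prop. \ref{core} below, applied to a multiple of the pair $(L,cH_0)$, gives
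\[h_N(y_\nu)-b\,h_E(y_\nu)\geq-o(\hh(P_\nu)).\]
As $h_E$ is bounded below outside $E$, the claim follows.
\end{proof}

\begin{prop}\label{core}
Let $L$ be very ample on $Y$, let $H$ be symmetric and very ample on $A$, and assume that $a_*L$ is numerically equivalent to $\deg(a)H$. Then
\[\liminf_\nu\ h_L(y_\nu)/\hh_H(P_\nu)\geq1.\]
\end{prop}

The proof occupies the rest of this section. We write $\hh=\hh_H$ and $\hh_\nu=\hh(P_\nu)$. Suppose that, after passing to a subsequence, there is a rational $0<\epsilon<1/2$ with
\begin{equation}\limsup_\nu\ h_L(y_\nu)/\hh_\nu<1-2\epsilon.\label{violation}\end{equation}
Embed $Y$ in $\bp^r$ by $L$, with homogeneous coordinates $X_0,\dots,X_r$. In place of the usual induction over product subvarieties we make one minimal choice at the start.

\begin{lemma}\label{family}
After passing to a subsequence, enlarging $K$ and changing coordinates, there are an affine variety $T$, a closed subvariety $\cv\subseteq Y\times T$, an integer $d\geq1$ and points $t_\nu\in T(\bar K)$ with the following properties.
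\begin{itemize}
\item[a)] The $(y_\nu,t_\nu)$ form a generic sequence in $\cv$, and $h(t_\nu)=o(\hh_\nu)$ for the height given by an immersion of $T$ in a projective space.
\item[b)] $\cv\to Y$ is dominant, and $\cv\to T$ is flat with geometrically integral fibres $V_t$ of dimension $d$.
\item[c)] For each $j>d$ there is a form $Q_j\in\co(T)[X_0,\dots,X_d,X_j]$, monic in $X_j$ and vanishing on $\cv$. Neither $X_0$ nor $\partial Q_j/\partial X_j$ vanishes at any $(y_\nu,t_\nu)$.
\item[d)] Along no subsequence are there nonzero forms $G_\nu\in\bar K[X_0,\dots,X_d]$ of bounded degree with $G_\nu(y_\nu)=0$ and $h(G_\nu)=o(\hh_\nu)$.
\end{itemize}
\end{lemma}

\begin{proof}
Every sequence of points has a subsequence which is generic in some closed subvariety, namely in a minimal closed subset containing infinitely many terms. Consider all choices of a subsequence and of points $t_\nu$ of height $o(\hh_\nu)$ in some projective space, such that $(y_\nu,t_\nu)$ is generic in a subvariety $\cv$. A constant $t_\nu$ is one such choice. Let $T$ be the image of $\cv$ in the second factor, and make the choice so that $d=\dim\cv-\dim T$ is minimal. If $d=0$ then $h_L(y_\nu)=O(1+h(t_\nu))$, which is impossible because $\hh_\nu=O(h_L(y_\nu))$.

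Replace $T$ by a model of the algebraic closure of $\bar K(T)$ in $\bar K(\cv)$. This changes $\cv$ birationally, and the new parameters have height $O(1+h(t_\nu))$. The generic fibre is now geometrically integral. Choose coordinates so that $X_0,\dots,X_d$ give a Noether normalization of its homogeneous coordinate ring, and let $Q_j$ be the minimal polynomial of $X_j$. Shrinking $T$ and omitting finitely many $\nu$ gives a), b) and c).

If forms as in d) existed, we could assume that they have the same degree and adjoin their coefficient vectors to $t_\nu$ by a Segre embedding. The fibres of the resulting family lie in the sets $V_t\cap\{G=0\}$, which have dimension $d-1$. This contradicts the minimality of $d$.
\end{proof}

\subsection{The auxiliary line bundle}
Given $t_1,\dots,t_m\in T(\bar K)$ and positive integers $s_1,\dots,s_m$, put $Z=V_{t_1}\times\dots\times V_{t_m}$ and $n=md$. Let $a_i:Z\to A$ be induced by the $i$-th projection, let $L_i$ be the pullback of $L$ from the $i$-th factor, and let $H_i=a_i^*H$. We set
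\[\alpha=\sum_is_i^2L_i,\qquad\beta=\sum_is_i^2H_i,\qquad\Delta^\pm=\sum_{i<m}(s_ia_i\pm s_{i+1}a_{i+1})^*H\]
and $\Delta=\Delta^-$. These bundles are globally generated, and the parallelogram law gives
\begin{equation}4\beta-\Delta=\Delta^++2s_1^2H_1+2s_m^2H_m.\label{parallel}\end{equation}

\begin{lemma}\label{big}
There are integers $m\geq2$ and $M>0$ such that, for all $t_i$ and $s_i$, the class
\[\cl=\alpha-(1-\epsilon)\beta+M\Delta\]
has volume at least $\prod_is_i^{2d}$.
\end{lemma}

\begin{proof}
The numbers $\alpha^i\beta^j\Delta^{n-i-j}$ do not depend on $t_1,\dots,t_m$, by flatness. Consider the ring automorphism of $H^*(Z(\bc),\bq)$ which multiplies the K\"unneth component of multidegree $(k_1,\dots,k_m)$ by $\prod s_i^{k_i}$. It carries the classes $\alpha,\beta,\Delta$ for $s=(1,\dots,1)$ to those for $(s_1,\dots,s_m)$. Hence
\begin{equation}\alpha^i\beta^j\Delta^{n-i-j}=I_{ij}\cdot\prod_ls_l^{2d}\label{homog}\end{equation}
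with integers $I_{ij}$ depending only on $m$. We compute them with $s=(1,\dots,1)$ on $Z=V^m$, where $V$ is the geometric generic fibre of $\cv\to T$.

Since $\cv\to Y$ is dominant, $V$ is generically finite over $U=a(V)$, say of degree $b$. Let $B$ be the identity component of the stabilizer of $U$, and put $e=\dim B\leq d$. As an abelian subvariety of $A$, it is defined over $\bar K$. The fibre through $(u_1,\dots,u_m)$ of the difference map $U^m\to A^{m-1}$ is isomorphic to $\bigcap_i(U-u_i)$. For large $m$ and suitable $u_i$ this intersection is the stabilizer of $U$. So $U^m/B\to A^{m-1}$ is generically finite onto its image, where $B$ acts diagonally. It follows that $\Delta$ has numerical dimension $n-e$, and that $\Delta^{n-e}$ is numerically a positive multiple of the generic fibre $F$ of $V^m\to U^m/B$.

Let $W$ be the geometric generic fibre of $V\to U/B$. It maps with degree $b$ onto a coset of $B$, which we identify with $B$ by a translation. Define numerical classes on $B$ by
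\[\mu_k=b^{-1}a_*(L^k\cdot W).\]
Then $\mu_0=1$, and we claim that $\mu_1=H|_B$. Indeed, a generic point of $V$ is a generic point of $Y$, so $W$ is a union of components of the geometric generic fibre of $Y\to A/B$. The components of that fibre are Galois conjugate, and the Galois action on numerical classes of divisors on $B$ is trivial. They therefore have the same degree over $B$ and give the same pushforward of $L$. The degrees add up to $\deg(a)$ and the pushforwards add up to $\deg(a)H|_B$, which proves the claim.

The fibre $F$ is the preimage, in a product of $m$ such fibres $W$, of a generic translate of the diagonal $B\subseteq B^m$. By the projection formula
\[\prod_iL_i^{k_i}H_i^{l_i}\cdot F=b^m\,\mu_{k_1}\cdots\mu_{k_m}\cdot(H|_B)^{\sum l_i}\qquad\text{if }\sum_i(k_i+l_i)=e.\]
Expand $\alpha^k\beta^{e-k}$ as a sum of $m^e$ monomials. Those involving $e$ different factors of $V^m$ contribute $b^m(H|_B)^e$ each. There are $O(m^{e-1})$ others, and they contribute $O(b^m)$ each. Thus
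\[\alpha^k\beta^{e-k}\cdot F=b^mm^e(H|_B)^e\,(1+O(1/m))\qquad(0\leq k\leq e).\]
For large $m$, conditions a) and b) of Prop. \ref{volprop} follow, with the $\delta$ attached to $e$ and $\epsilon$. Fix such an $m$. By (\ref{homog}) these conditions hold for all $t_i$ and $s_i$, and so does c) with a fixed $C$. Moreover $w\geq\prod s_i^{2d}$. Now apply Prop. \ref{volprop}.
\end{proof}

From now on $m$ and $M$ are fixed, and the $s_i$ are divisible by the denominator of $\epsilon$, so that $\cl$ is a line bundle. The letter $C$ denotes positive constants depending only on $Y,L,H,\epsilon,m,M$ and the family $\cv$ with its equations $Q_j$. The same applies to families of constants $c_v\geq0$, which depend only on the place of $K$ below $v$ and vanish for almost all places of $K$.

Give $L$ its standard adelic metric, which is Fubini--Study at infinity, and give $H$ its canonical metric. These are nef adelic line bundles $\bar L$, $\bar H$, that is, uniform limits of nef hermitian models \cite{Zh}. They induce metrics on all the bundles above, and (\ref{parallel}) is an isometry. For a nonzero global section $f$ put $h(f)=\sum_v\log\|f\|_{v,\sup}$.

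\begin{lemma}\label{siegel}
For some $k\geq1$ there is a nonzero $f\in H^0(Z,k\cl)$ with
\[h(f)\leq Ck\sum_is_i^2(1+h(t_i)).\]
\end{lemma}

\begin{proof}
For ample hermitian line bundles $\bar\cl_1,\bar\cl_2$ on an arithmetic variety with generic fibre of dimension $n$, Yuan's inequality \cite{Yu}[Thm. 2.2] states that
\[\chi_{\sup}(k(\bar\cl_1-\bar\cl_2))\geq\frac{\bar\cl_1^{\,n+1}-(n+1)\bar\cl_1^{\,n}\bar\cl_2}{(n+1)!}\,k^{n+1}+o(k^{n+1}).\]
If $\cl_1-\cl_2$ is big, Minkowski's theorem then gives nonzero sections $f$ of $k(\cl_1-\cl_2)$ with $h(f)/k$ exceeding $\bar\cl_1^{\,n}\bar\cl_2/\vol(\cl_1-\cl_2)$ by as little as we like. This consequence extends to nef adelic bundles by approximating the metrics and adding the same small ample class to both bundles.

We apply it with $\bar\cl_1=\bar\alpha+M\bar\Delta$ and $\bar\cl_2=(1-\epsilon)\bar\beta$. By (\ref{parallel}), the classes $4M(\bar\alpha+\bar\beta)-\bar\cl_1$ and $\bar\alpha+\bar\beta-\bar\cl_2$ are nef. Hence
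\[\bar\cl_1^{\,n}\bar\cl_2\leq C(\bar\alpha+\bar\beta)^{n+1}\leq C\prod_is_i^{2d}\cdot\sum_is_i^2\,(\bar L+a^*\bar H)^{d+1}\cdot V_{t_i}.\]
Up to a bounded error, $(\bar L+a^*\bar H)^{d+1}\cdot V_t$ is the height of the Chow point of $V_t$ in the embedding by $L+a^*H$ \cite{BGS}[Sec. 4.3]. The Chow point is a morphism on $T$, so its height is at most $C(1+h(t))$. Dividing by the volume and using Lemma \ref{big} completes the proof.
\end{proof}

\subsection{The index}
By the Mordell--Weil theorem we may assume that the unit vectors $P_\nu/\sqrt{\hh_\nu}$ converge in the Euclidean space $A(K)\otimes\br$. Let $\eta>0$ be small. Choose $m$ terms of the sequence, which we renumber $1,\dots,m$, such that their unit vectors are within $\eta$ of each other and
\[1+h(t_i)\leq\eta\,\hh_i,\qquad\hh_i\leq\eta\,\hh_{i+1},\qquad h_L(y_i)\leq(1-2\epsilon)\hh_i.\]
Then choose a large real number $\Lambda$ and integers $s_i$ as above with $|s_i^2\hh_i/\Lambda-1|\leq\eta$. Put $y=(y_1,\dots,y_m)\in Z$ and take $f$ from Lemma \ref{siegel}. We have $\hh(s_iP_i-s_{i+1}P_{i+1})\leq C\eta\Lambda$, and therefore
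\begin{equation}s_1^2\leq2\eta\Lambda,\qquad h(f)\leq C\eta k\Lambda,\qquad h_{\bar\cl}(y)\leq-(\epsilon m-C\eta)\Lambda.\label{estimates}\end{equation}

Choose an integer $c_0>0$ such that $c_0L-a^*H$ is globally generated, and put $c=1+4Mc_0$. Then
\[c\alpha-\cl=4M(c_0\alpha-\beta)+(1-\epsilon)\beta+M(4\beta-\Delta).\]
By (\ref{parallel}) this is a tensor product of at most $Cs_1^2$ pullbacks of $H$ and $c_0L-a^*H$. It is generated by the monomials $q$ in the pullbacks of fixed generating sections of these two bundles. At each place $v$ we have
\begin{equation}\log\|q\|_{v,\sup}\leq c_vs_1^2\ \text{ for all }q,\qquad\log\|q(y)\|_v\geq-c_vs_1^2\ \text{ for some }q.\label{monomials}\end{equation}

By Lemma \ref{family} c), the map $\pi=(X_0:\dots:X_d):V_{t_i}\to\bp^d$ is finite, and it is \'etale at $y_i$. Let $u_i$ be the $d$-tuple of functions $X_j/X_0$, $1\leq j\leq d$, translated so as to vanish at $y_i$. The \emph{index} of $f$ at $y$ is the minimum of $\sum_i|\kappa_i|/(ks_i^2)$ over the monomials $u_1^{\kappa_1}\cdots u_m^{\kappa_m}$ which occur in the Taylor expansion of $f$ in a local trivialization.

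\begin{lemma}\label{index}
There is $\sigma>0$, independent of $\eta$, such that the index of $f$ at $y$ is at least $\sigma$ for all small $\eta$.
\end{lemma}

\begin{proof}
We first bound the radius of convergence of the local inverse of $\pi$ at $y_i$. For $j>d$ let $z$ be $X_j/X_0$ minus its value at $y_i$. After division by the partial derivative at $y_i$, the equation $Q_j=0$ becomes
\[z=\sum_{(\kappa,l)\neq(0,0),(0,1)}b_{\kappa l}\,u_i^\kappa z^l,\]
with a bounded number of terms. Let $R_{i,v}$ be the maximum of $1$ and the $|b_{\kappa l}|_v$, for all $j$. Then $\sum_v\log R_{i,v}\leq C(1+h_L(y_i)+h(t_i))\leq C\hh_i$. Let $\theta_v$ be $1$ at finite places and a sufficiently small constant at infinite places, and put $r_{i,v}=(\theta_v/R_{i,v})^2$. For $|u_i|_v<r_{i,v}$ the right hand side of the equation is a contraction on a disc around $0$ of radius at most $\theta_v/R_{i,v}$. So the local inverse of $\pi$ is analytic on this polydisc, each $X_j/X_0$ varies by at most $1$ on it, and
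\[\sum_v\log(1/r_{i,v})\leq C\hh_i.\]
In particular $\log\|X_0\|_v$ varies by at most $c_v$ on the polydisc.

Let $\kappa=(\kappa_1,\dots,\kappa_m)$ realize the index. By minimality, the corresponding Taylor coefficient is a well defined nonzero element $f_\kappa$ of the fibre of $k\cl$ at $y$. For each $v$ choose $q$ satisfying both inequalities in (\ref{monomials}). Apply Cauchy's inequality to the function obtained by dividing $fq^k\in H^0(Z,kc\alpha)$ by the appropriate power of $X_0$ on each factor. This gives
\[\log\|f_\kappa\|_v\leq\log\|f\|_{v,\sup}+c_vks_1^2+\sum_i|\kappa_i|\log(1/r_{i,v}).\]
The sum of the left hand side over $v$ is $-k\,h_{\bar\cl}(y)$. By (\ref{estimates}) we obtain
\[(\epsilon m-C\eta)k\Lambda\leq C\sum_i|\kappa_i|\hh_i\leq Ck\Lambda\sum_i\frac{|\kappa_i|}{ks_i^2},\]
which proves the lemma.
\end{proof}

\subsection{End of the proof}
We use Faltings' product theorem \cite{Fa91}[Thms. 3.1, 3.3], \cite{Ev} in the following form. Given $m$, $d$ and $\sigma'>0$ there is $C'$ with this property. Let $F$ be a nonzero multihomogeneous form over $\bar\bq$ on $(\bp^d)^m$, of multidegree $(\delta_1,\dots,\delta_m)$ with $\delta_i/\delta_{i+1}\geq C'$. Assume that $F$ has index at least $\sigma'$ at $(x_1,\dots,x_m)$, with respect to the weights $1/\delta_i$. Then some $x_i$ lies on a proper subvariety of $\bp^d$ of degree at most $C'$ and height at most $C'(\delta_1+h(F))/\delta_i$. By passing to a linear projection and enlarging $C'$, we may take this subvariety to be a hypersurface.

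Choose a monomial $q$ with $q(y)\neq0$. Let $F$ be the norm of $fq^k$ under the finite map $Z\to(\bp^d)^m$, whose degree $N$ is independent of $\eta$. Then $F$ is a nonzero form of multidegree $\delta_i=Ncks_i^2$. The quotient of $F$ by $fq^k$ is integral over $(\bp^d)^m$, hence regular at the smooth point $y$. By Lemma \ref{index}, the index of $F$ at the image of $y$ is therefore at least $\sigma/(Nc)$.

At each place the coefficients of $F$ are bounded by its supremum on the unit polytorus. Above this polytorus, the monic equations $Q_j$ bound the coordinates on $V_{t_i}$ by numbers $e^{\lambda_{i,v}}$ with $\sum_v\lambda_{i,v}\leq C(1+h(t_i))$. Thus
\[h(F)\leq N\,h(fq^k)+C\sum_i\delta_i(1+h(t_i))\leq C\eta k\Lambda.\]
For small $\eta$ the ratios $\delta_i/\delta_{i+1}$ are large and the product theorem applies. It yields an index $i$ and a nonzero form $G(X_0,\dots,X_d)$ with
\[G(y_i)=0,\qquad\deg G\leq C,\qquad h(G)\leq C\eta\Lambda/s_i^2\leq C\eta\,\hh_i.\]
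Since $\hh_i\geq1/\eta$, letting $\eta\to0$ produces a subsequence which contradicts Lemma \ref{family} d). Hence (\ref{violation}) is impossible, and Prop. \ref{core} is proved.\qed

\section{Vertical boundary divisors}\label{sec:vertical}

Let $X$ be a smooth quasi-projective variety with dense integral points. Choose a smooth projective compactification $\bar X$ whose boundary $\bigcup_jB_j$ has simple normal crossings. We enlarge $K$ and $S$ whenever necessary.

By Vojta's theorem \cite{Vo96}[Thm. 0.2], a closed subvariety of a semiabelian variety with dense integral points is a translate of a semiabelian subvariety. Hence the map $X\to G$ to the semiabelian Albanese variety is dominant, and the Albanese map $a:\bar X\to A$ is surjective. We call $B_j$ \emph{horizontal} if $a(B_j)=A$, and \emph{vertical} otherwise.

\begin{prop}\label{vertical}
The classes of the vertical $B_j$ are linearly independent in $H^2(\bar X,\bq)/a^*H^2(A,\bq)$.
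\end{prop}

\begin{proof}
Suppose that a nonzero divisor $D$ supported on the vertical components has class $a^*\xi$. Since $a^*$ is an injective morphism of Hodge structures, $\xi$ is a rational divisor class. As $\Pic^0(\bar X)=a^*\Pic^0(A)$, a multiple of $D$ is the divisor of a rational section of the pullback of a line bundle on $A$.

So there exist a quotient abelian variety $A'$ of $A$, a line bundle $\cm$ on $A'$, and a rational section $z$ of $\cm$ on $\bar X$ whose divisor is nonzero, is supported on the boundary, and has no component dominating $A'$. Choose these with $\dim A'$ minimal. Necessarily $A'\neq0$. Let $\bar X\to Y_0\to A'$ be the Stein factorization. The section $z$ has no zeros or poles on the generic fibre of $\bar X\to Y_0$, so it comes from a rational section on $Y_0$. Its Weil divisor $D_0$ on the normal variety $Y_0$ is nonzero, since otherwise $z$ would trivialize $\cm$ on $Y_0$ and on $\bar X$. Let $\Theta\subset A'$ be the reduced image of the support of $D_0$. Then $z$ is a trivialization above $A'\setminus\Theta$.

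We claim that $\Theta$ is ample. If not, the identity component $B$ of its stabilizer is nonzero, and all components of $\Theta$ come from $A'/B$. Let $b$ be the degree of $Y_0\to A'$. The norm of $z$ is a rational section of $\cm^b$ with divisor supported on $\Theta$, so $\cm^b$ comes from $A'/B$. The section $z^b$ then contradicts the minimality of $A'$.

Let $Y$ be the closure of the graph of $z$ in the $\bp^1$-bundle $\bp(\co\oplus\cm)$ over $Y_0$. Let $E$ be the pullback to $Y$ of the sum of the zero section and the section at infinity. The map $Y\to A'$ is generically finite and surjective. The pushforward of $E$ is at least $\Theta$, hence ample. For an adelic metric on $\cm$ and points $y$ not lying over $\Theta$ we have
\begin{equation}h_E(y)=\sum_v\bigl|\log\|z(y)\|_v\bigr|+O(1).\label{hE}\end{equation}
Take a generic sequence of integral points of $X$. After omitting finitely many terms, it maps to generic sequences $y_\nu\in Y(K)$ and $P_\nu\in A'(K)$. By Prop. \ref{heightprop},
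\begin{equation}\liminf_\nu\ h_E(y_\nu)/\hh(P_\nu)>0.\label{positive}\end{equation}

On the other hand $z$ trivializes $\cm$ on $X$. For $S$ large enough it does so on the integral model, and the terms of (\ref{hE}) with $v\notin S$ vanish at the $y_\nu$. The characteristic polynomials of $z$ and $z^{-1}$ over $A'$ have poles only along $\Theta$. So for $v\in S$
\[\bigl|\log\|z(y_\nu)\|_v\bigr|=O\bigl(1+\lambda_{\Theta,v}(P_\nu)\bigr),\]
where $\lambda_{\Theta,v}\geq0$ is a local Weil function. By Faltings' approximation theorem \cite{Fa91}[Thm. 2], for each $\kappa>0$ only finitely many $P\in(A'\setminus\Theta)(K)$ satisfy $\lambda_{\Theta,v}(P)>\kappa\hh(P)$. Therefore $h_E(y_\nu)=o(\hh(P_\nu))$, which contradicts (\ref{positive}).
\end{proof}

\section{The fundamental group}\label{sec:pi1}

For any smooth quasi-projective $X$ with compactification as above, Morgan \cite{Mo} shows that the de Rham algebra of $X(\bc)$ is quasi-isomorphic to the Gysin algebra $\mathcal E$. In low degrees, with complex coefficients,
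\begin{align*}
\mathcal E^1&=H^1(\bar X)\oplus\bigoplus_j\bc e_j,\\
\mathcal E^2&=H^2(\bar X)\oplus\bigoplus_jH^1(B_j)e_j\oplus\bigoplus_{i<j}H^0(B_i\cap B_j)e_ie_j,
\end{align*}
and $de_j=[B_j]$. Consequently the complex Malcev Lie algebra of $\Gamma$ is the completion of the Lie algebra $\fg$ generated by the dual of $\mathcal E^1$, with relations dual to the differential and the product \cite{Mo}, \cite{PS}. Writing $\fg_i$ for the lower central series, we have $\fg_i/\fg_{i+1}\cong(\Gamma_i/\Gamma_{i+1})\otimes\bc$.

Explicitly, $\fg$ is graded by weight, and is generated by $V=H_1(\bar X)=H_1(A)$ in weight one and by elements $\tau_j$, dual to the $e_j$, in weight two. For $\gamma\in H_2(\bar X)$ let $\langle\gamma\rangle$ be the image of $a_*\gamma\in H_2(A)=\bigwedge^2V$ under the bracket. Up to a choice of sign, the relations of weight two and three are
\begin{equation}\langle\gamma\rangle=\sum_j(\gamma\cdot B_j)\tau_j,\qquad[\tau_j,x]=0\ \text{ for }x\in\operatorname{im}(H_1(B_j)\to V).\label{relations}\end{equation}

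\begin{prop}\label{mainprop}
If $X$ has dense integral points, then $\Gamma_3/\Gamma_4$ is finite.
\end{prop}

\begin{proof}
If $B_j$ is horizontal then $H_1(B_j)\to V$ is surjective, so $\tau_j$ commutes with $V$. Let $B_j$ be vertical. By Prop. \ref{vertical} there is $\gamma\in H_2(\bar X)$ with $a_*\gamma=0$, $\gamma\cdot B_j=1$, and $\gamma\cdot B_i=0$ for all other vertical $B_i$. By (\ref{relations}), $\tau_j$ is a linear combination of the $\tau_i$ with $B_i$ horizontal. Thus every $\tau_j$ commutes with $V$, and hence with $[V,V]$. The map $a_*$ is surjective on $H_2$, so (\ref{relations}) also shows that $[V,V]$ lies in the span of the $\tau_j$. It follows that $[V,V]$ is central in $\fg$.

Next we show that $[\tau_i,\tau_j]\in\fg_3$. The space $\fg_2/\fg_3$ is dual, compatibly with weights, to the kernel of the cup product
\[\textstyle\bigwedge^2H^1(X)=H^2(G)\to H^2(X).\]
This kernel is a mixed Hodge substructure of $H^2(G)$. If it had a nonzero part of weight four, necessarily of type $(2,2)$, it would meet $F^2H^2(G)$, which is the space of invariant $2$-forms on $G$. But $X\to G$ is dominant, so a nonzero invariant form pulls back to a nonzero logarithmic form on $\bar X$. Such a form has nonzero class in $H^2(X)$ \cite{De}[3.2.13, 3.2.14]. So $\fg_2/\fg_3$ vanishes in weight four, as required.

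We conclude that $\fg_2=[V,V]+\fg_3$, and hence that $\fg_3=[\fg,\fg_2]=\fg_4$. Since $\Gamma_3/\Gamma_4$ is a finitely generated abelian group, it is finite.
\end{proof}

\begin{corollary}
Assume that $X$ has dense integral points, and let $\rho:\Gamma\to\mathrm{GL}_N(\bc)$ have virtually solvable image. Then $\rho(\Gamma)$ has a subgroup of finite index which is nilpotent of class at most two.
\end{corollary}

\begin{proof}
By the Chevalley--Weil theorem, every connected finite \'etale cover of $X$ has dense integral points. We first show that $H^1(\Gamma,\bc_\chi)=0$ for every character $\chi$ of infinite order. The characters with nonzero $H^1$ form a finite union of torsion translates of subtori \cite{BW}. If $\chi$ were among them, some component would have positive dimension. On a finite \'etale cover of $X$ there would then be a component of positive dimension through the trivial character. By \cite{Ar}[V, Prop. 1.7] this cover would dominate a curve of negative Euler characteristic, contrary to the theorems of Siegel and Faltings.

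Now pass to a cover on which $\rho$ is upper triangular, $\rho(\Gamma)$ is torsion free, and the values of the diagonal characters $\chi_i$ generate a torsion free group. By the above, $\operatorname{Ext}^1_\Gamma(\chi_i,\chi_j)=0$ whenever $\chi_i\neq\chi_j$. So $\rho$ is a direct sum of twists of unipotent representations by characters. Its image is torsion free and nilpotent, and has class at most two by Prop. \ref{mainprop}.
\end{proof}

\begin{remark}
The bound two cannot be lowered. Let $X$ be the complement of the zero section in an ample line bundle on a nonzero abelian variety $A$. Then $\Gamma$ is a Heisenberg group. Choose $K$ and $S$ so that $A(K)$ is dense, $A$ has good reduction outside $S$, and $\co_S$ is a principal ideal domain with infinitely many units. Then the fibre of $X$ over every point of $A(K)$ has infinitely many integral points.
\end{remark}

\begin{remark}\label{example}
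Dominance of $X\to G$ does not imply (\ref{main}). Let $E$ be an elliptic curve and let $p_1,p_2,p_3:E^2\to E$ send $(P,Q)$ to $P$, $Q$ and $-P-Q$. Let $\bar X$ be the blowup of $E^2$ at the origin, let $B_i$ be the strict transform of $F_i=\ker p_i$, and put $X=\bar X\setminus\bigcup B_i$. The classes of the $B_i$ are linearly independent, so $G=E^2$ and $X\to G$ is birational.

The elements $\theta_i=e_i-e_3$, $i=1,2$, have linearly independent differentials $[F_i]-[F_3]\in\bigwedge^2H^1(X)$. They are therefore generators of the second stage of the $1$-minimal model of $\mathcal E$. For $0\neq\omega\in H^1(E)$ consider
\[\theta_1\wedge p_1^*\omega+\theta_2\wedge p_2^*\omega\]
in that stage. It is closed because $\sum_ip_i^*\omega=0$ and $[F_i]\wedge p_i^*\omega=0$. It is not exact, since it does not lie in $\bigwedge^2H^1(X)$. Its image $\sum_ie_i\,p_i^*\omega$ in $\mathcal E^2$ is zero because $p_i$ is constant on $B_i$. Hence the model has a nontrivial third stage, and $\Gamma_3/\Gamma_4$ is infinite. By Prop. \ref{mainprop}, the integral points of $X$ are never dense. They correspond to pairs of rational points for which $P$, $Q$ and $P+Q$ have the same denominator outside $S$.
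\end{remark}

\begin{thebibliography}{99}

\bibitem{AC} R. Aguilar Aguilar and F. Campana, \emph{The nilpotent quotients of normal quasi-projective varieties with proper quasi-Albanese map}, preprint (2023).

\bibitem{Ar} D. Arapura, \emph{Geometry of cohomology support loci for local systems I}, J. Algebraic Geom. 6 (1997).

\bibitem{BGS} J.-B. Bost, H. Gillet and C. Soul\'e, \emph{Heights of projective varieties and positive Green forms}, J. Amer. Math. Soc. 7 (1994).

\bibitem{BFJ} S. Boucksom, C. Favre and M. Jonsson, \emph{Differentiability of volumes of divisors and a problem of Teissier}, J. Algebraic Geom. 18 (2009).

\bibitem{BW} N. Budur and B. Wang, \emph{Cohomology jump loci of quasi-projective varieties}, Ann. Sci. \'Ec. Norm. Sup\'er. 48 (2015).

\bibitem{BCZ} Y. Bugeaud, P. Corvaja and U. Zannier, \emph{An upper bound for the G.C.D. of $a^n-1$ and $b^n-1$}, Math. Z. 243 (2003).

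\bibitem{CDY} B. Cadorel, Y. Deng and K. Yamanoi, \emph{Hyperbolicity and fundamental groups of complex quasi-projective varieties}, preprint (2022).

\bibitem{Ca95} F. Campana, \emph{Remarques sur les groupes de K\"ahler nilpotents}, Ann. Sci. \'Ec. Norm. Sup\'er. 28 (1995).

\bibitem{Ca04} F. Campana, \emph{Orbifolds, special varieties and classification theory}, Ann. Inst. Fourier 54 (2004).

\bibitem{CDHP} J. Cao, Y. Deng, C. Hacon and M. P\u aun, \emph{Two-step nilpotent monodromy of local systems on special varieties}, preprint (2026).

\bibitem{De} P. Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES 40 (1971).

\bibitem{Ev} J.-H. Evertse, \emph{An explicit version of Faltings' Product Theorem and an improvement of Roth's lemma}, Acta Arith. 73 (1995).

\bibitem{Fa91} G. Faltings, \emph{Diophantine approximation on abelian varieties}, Ann. of Math. 133 (1991).

\bibitem{Fa94} G. Faltings, \emph{The general case of S. Lang's conjecture}, in: Barsotti Symposium in Algebraic Geometry, Academic Press, 1994.

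\bibitem{Ha} D. Hast, \emph{Functional transcendence for the unipotent Albanese map}, Algebra Number Theory 15 (2021).

\bibitem{JR} A. Javanpeykar and E. Rousseau, \emph{Albanese maps and fundamental groups of varieties with many rational points over function fields}, Int. Math. Res. Not. (2022).

\bibitem{La} R. Lazarsfeld, \emph{Positivity in Algebraic Geometry I, II}, Springer, 2004.

\bibitem{Le} A. Levin, \emph{Greatest common divisors and Vojta's conjecture for blowups of algebraic tori}, Invent. Math. 215 (2019).

\bibitem{Mo} J. Morgan, \emph{The algebraic topology of smooth algebraic varieties}, Publ. Math. IH\'ES 48 (1978).

\bibitem{PS} S. Papadima and A. Suciu, \emph{Infinitesimal finiteness obstructions}, J. London Math. Soc. 99 (2019).

\bibitem{RG} M. Raynaud and L. Gruson, \emph{Crit\`eres de platitude et de projectivit\'e}, Invent. Math. 13 (1971).

\bibitem{Ro} V. Rogov, \emph{O-minimal geometry of higher Albanese manifolds}, preprint (2025).

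\bibitem{Si} J. Silverman, \emph{Generalized greatest common divisors, divisibility sequences, and Vojta's conjecture for blowups}, Monatsh. Math. 145 (2005).

\bibitem{Vo91} P. Vojta, \emph{Siegel's theorem in the compact case}, Ann. of Math. 133 (1991).

\bibitem{Vo96} P. Vojta, \emph{Integral points on subvarieties of semiabelian varieties I}, Invent. Math. 126 (1996).

\bibitem{Ya} K. Yamanoi, \emph{Holomorphic curves in abelian varieties and intersections with higher codimensional subvarieties}, Forum Math. 16 (2004).

\bibitem{Yu} X. Yuan, \emph{Big line bundles over arithmetic varieties}, Invent. Math. 173 (2008).

\bibitem{Zh} S. Zhang, \emph{Small points and adelic metrics}, J. Algebraic Geom. 4 (1995).

\end{thebibliography}

\end{document}
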